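\documentclass[a4paper,UKenglish]{lipics-v2019}
\usepackage{amsmath,amssymb}

\title{Node connectivity and cuts from nearest neighbor queries}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\titlerunning{Node connectivity and cuts from nearest neighbor queries}
\authorrunning{Claude}
\Copyright{Claude}
\nolinenumbers

\newcommand{\sem}{\setminus}
\newcommand{\subs}{\subseteq}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\de}{\delta}
\newcommand{\eps}{\epsilon}
\newcommand{\Ga}{\Gamma}
\newcommand{\tO}{\tilde{O}}
\newcommand{\gap}{{\sf gap}}
\newcommand{\opt}{{\sf opt}}

\begin{document}
\maketitle

\begin{abstract}
The connectivity $\ka(s,t)$ of two nodes in an $n$-node graph is the largest number of internally disjoint $st$-paths. A table that holds $\ka(s,t)$ and a minimum $st$-cut for every pair answers connectivity and cut queries in $O(1)$ time. On dense graphs, the published constructions of this table, and of its compact substitutes, are no faster than one maximum flow per pair, which takes $n^{4+o(1)}$ time. We construct the table in randomized time $O(n^{3.63})$, or $n^{3.5+o(1)}$ if $\omega=2$, even for directed graphs with node capacities. For a single source the time is $n^{(3+\omega)/2+o(1)}$.

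These bounds follow from a general theorem. A transportation problem on $n$ nodes with polynomially bounded integer data can be solved exactly by $n^{1+o(1)}$ operations on dynamic weighted nearest neighbor structures, and $n^{1+o(1)}$ further time. Earlier reductions of this type need about $n^{3/2}$ operations, already for matchings.

The theorem also gives almost linear time algorithms for minimum node cuts in disk graphs, for Euclidean bottleneck matching in the plane, and for the planar earth mover's distance with inverse polynomial error.
\end{abstract}

\section{Introduction} \label{s:intro}

Let $G=(V,E)$ be a directed or undirected simple graph with $n$ nodes and $m$ edges. An {\bf $st$-cut} consists of the edge $st$, if it exists, and of a set of nodes in $V \sem \{s,t\}$ that meets all other $st$-paths. The smallest size $\ka(s,t)$ of an $st$-cut is also the largest number of internally disjoint $st$-paths. If the nodes have capacities, a minimum $st$-cut is one whose nodes have the least total capacity. We want to preprocess $G$ for the following queries.

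\begin{tabbing}
{\sc con}$(s,t)$ \ \= (connectivity query): \ \ \= Report the value of a minimum $st$-cut. \\
{\sc cut}$(s,t)$ \> (cut query): \> Report a pointer to a minimum $st$-cut.
\end{tabbing}

Much is known about the space needed for these queries in undirected graphs, when only connectivities up to $k$ matter. Nutov \cite{N} answers connectivity queries in $O(1)$ time with space $O(k^2n)$, and cut queries with a list of $O(k^2n)$ cuts. Pettie, Saranurak \& Yin \cite{PSY} answer connectivity queries in $O(\log n)$ time with space $O(kn\log n)$, and prove that $\Omega(kn)$ bits are necessary. So for $k=\Theta(n)$ the plain $n \times n$ table has nearly optimal size. What remains is the construction time, a question that \cite{N} leaves open.

One maximum flow computation \cite{CKL} per pair fills the table in time $n^2m^{1+o(1)}$. Faster algorithms exist when $k$ or $m$ is small, see Table~\ref{tbl}, but none of them improves on $n^4$ for dense graphs with large connectivities. The problem is at least as hard as detecting a $4$-clique, both in directed graphs \cite{AGI} and in undirected graphs \cite{HLSW}. An improvement is thus expected to need fast matrix multiplication. Trabelsi \cite{T1,T2} showed that the answers can be {\em verified} in subquartic time, and asks in \cite{T2} whether all maximum flow values of a dense directed graph can be {\em computed} in time $O(n^{4-\eps})$. We show that they can when the capacities are on the nodes.

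Let $\omega$ be the exponent of square matrix multiplication, and let $\omega_2$ be the exponent of multiplying an $n \times n$ matrix by an $n \times n^2$ matrix. We use the bounds $\omega<2.372$ \cite{ADV} and $\omega_2<3.252$ \cite{LU}. Throughout, all input numbers are integers of absolute value $n^{O(1)}$, and ``w.h.p.'' means with probability at least $1-n^{-c}$ for any desired constant $c$.

\begin{theorem} \label{t1}
In a directed or undirected graph with positive node capacities, minimum $st$-cuts for all pairs $s,t$ can be computed w.h.p.\ in time $n^{2+\omega_2/2+o(1)}=O(n^{3.63})$. Hence a data structure with $O(1)$ time for {\sc con} and {\sc cut} queries can be built within this bound. For a fixed $s$ and all $t$, the time is $n^{(3+\omega)/2+o(1)}=O(n^{2.69})$.
\end{theorem}

\begin{table}[htbp]
\begin{center}
\begin{tabular}{|c|c||c|c||c|} \hline
{\bf graph} & {\bf node capacities} & {\bf time} & {\bf dense case} & {\bf reference} \\ \hline\hline
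directed & general & $n^2m^{1+o(1)}$ & $n^{4+o(1)}$ & \cite{CKL} \\ \hline
directed & unit & $\tO(k^2n^\omega)$ & $\tO(n^{2+\omega})$ & \cite{AJ} \\ \hline
undirected & unit & $k^3m^{1+o(1)}$ & $n^{5+o(1)}$ & \cite{PSY} \\ \hline
undirected & unit & $m^{2+o(1)}$ & $n^{4+o(1)}$ & \cite{T1} \\ \hline
directed & general & $n^{2+\omega_2/2+o(1)}$ & $O(n^{3.63})$ & this paper \\ \hline
\end{tabular}
\end{center}
\caption{Time needed to prepare for connectivity queries on all pairs. Rows that involve $k$ handle only connectivities up to $k$. The dense case is $m=\Theta(n^2)$ and $k=\Theta(n)$.}
\label{tbl}
\end{table}

The exponent in Theorem~\ref{t1} is halfway between $4$ and the exponent $\omega_2$ of the matrix multiplication algorithm for $4$-clique. We do not close the remaining gap, and our method does not handle capacities on the edges of a dense graph.

To prove Theorem~\ref{t1} we must spend less time per pair than it takes to read the graph. We do this in a more general setting. An instance of the {\bf transportation problem} has a set $X$ of rows, a set $Y$ of columns, amounts $b_v \geq 0$ with $b(X)=b(Y)$, and costs $\ell_{uv} \geq 0$ for all pairs $uv \in X \times Y$. We seek a matrix $x \geq 0$ with row and column sums $b$ that minimizes $\sum \ell_{uv}x_{uv}$. Rows and columns are both called nodes.

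The costs are accessed as follows. A {\bf nearest neighbor structure} holds a set $S$ of rows, initially empty, each with an integer weight $w_u$. It supports insertions, deletions, and queries. A query specifies a column $v$, and returns a row $u \in S$ that minimizes $\ell_{uv}+w_u$, along with this minimum. The roles of rows and columns may be exchanged, and an algorithm may keep many such structures. Each insertion, deletion, or query is one {\bf NN operation}. Our main result is the following.

\begin{theorem} \label{t2}
An optimal solution to a transportation problem with $n$ nodes can be computed w.h.p.\ by $n^{1+o(1)}$ NN operations and $n^{1+o(1)}$ additional time.
\end{theorem}

Reductions of this type go back to Vaidya \cite{V}, who ran the Hungarian method on top of nearest neighbor searching. About $n^{3/2}$ operations suffice for maximum matchings \cite{EIK} and for minimum cost matchings \cite{SA}. Blikstad, van den Brand, Efron, Mukhopadhyay \& Nanongkai \cite{BBE} showed that $\tO(n)$ queries of a related kind determine an optimal matching. Their cutting plane method may change all the weights between two queries, and it spends a large polynomial time on choosing them. In Theorem~\ref{t2}, changes of single weights are counted, and so is all other work.

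In the plane, NN operations take polylogarithmic time. This gives the following.

\begin{theorem} \label{t3}
For $n$ points or disks in the plane, each of the following can be computed w.h.p.\ in expected time $n^{1+o(1)}$.
\begin{enumerate}[(i)]
\item A minimum $st$-cut in the intersection graph of disks with capacities.
\item A perfect matching between two point sets that minimizes the longest Euclidean edge.
\item An optimal transportation plan for squared Euclidean costs, and a plan within an additive $n^{-c}$ of the optimum for Euclidean costs, for any constant $c$.
\end{enumerate}
\end{theorem}

For comparison, Cabello \& Mulzer \cite{CM} solve (i) with unit capacities in time $\tO(n^{3/2})$. The best bounds we know of for the other two problems are $O(n^{4/3+\eps})$ for (ii) \cite{CCC}, and, at the accuracy of (iii), about $n^{3/2}$ for matchings \cite{SA} and $\tO(n^2)$ for general amounts \cite{AFP}.

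We now outline the proof of Theorem~\ref{t2}. We maintain a dual solution that may violate each constraint by some tolerance, as in cost scaling \cite{GT}. The tolerances are not uniform. They are attached to submatrices, called pieces, that have $n^{1+o(1)}$ nodes in total; a related role is played by the edge weights in \cite{BBST}. We keep the pieces almost rigid: on the way to an optimal dual solution, an average node has to move by only $n^{o(1)}$ tolerances relative to its piece. The dual solution is improved by the interior point method of van den Brand et al.\ \cite{BCK}, whose data structure we use as a black box. A node is examined only after it has moved relative to its piece, and a constraint is revealed only when it is nearly tight. To keep the number of revealed constraints small, we give smaller tolerances to random submatrices. This step combines constraint sampling in the spirit of Clarkson \cite{C} with random node subsets, as in the decomposition of Chuzhoy \& Khanna \cite{CK} that is studied in \cite{N}.

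Section~\ref{s2} derives Theorem~\ref{t1} from Theorem~\ref{t2}. Sections \ref{s3} and \ref{s4} prove Theorem~\ref{t2}, and Section~\ref{s5} proves Theorem~\ref{t3}.

\section{Connectivity and cut queries for all pairs (Theorem~\ref{t1})} \label{s2}

An {\bf adjacency structure} for $G$ holds a set $S \subs V$, initially empty, under insertions and deletions. Given $v$, it tells whether $v$ has an out-neighbor in $S$ and whether $v$ has an in-neighbor in $S$. An undirected edge is treated as two opposite arcs.

For costs in $\{0,1\}$, an NN operation reduces to $O(\log n)$ adjacency operations in the graph of zero cost pairs. Indeed, the answer to a query $v$ is either the lightest member of $S$ or the lightest neighbor of $v$ in $S$. Keep $S$ in a binary trie ordered by weight and then by index, with an adjacency structure at every trie node. Both candidates are then found by descending from the root.

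\begin{lemma} \label{l:pair}
A minimum $st$-cut in a graph with node capacities $c$ can be computed w.h.p.\ by $n^{1+o(1)}$ adjacency operations and $n^{1+o(1)}$ additional time.
\end{lemma}
\begin{proof}
We use the classical reduction to bipartite vertex cover. The out-neighbors of $s$ and the in-neighbors of $t$ are found by $O(n)$ operations. A node of both kinds lies in every $st$-cut. Delete these nodes, and also $s$ and $t$. Partition the remaining nodes into the out-neighbors $A$ of $s$, the in-neighbors $B$ of $t$, and the rest $I$. We need a minimum {\em separator}, which is a node set that meets every path from $A$ to $B$.

Form a bipartite graph with a row for each node of $A \cup I$ and a column for each node of $I \cup B$. Every copy of $v$ has capacity $c_v$. Join row $u$ to column $v$ if $u=v$ or $uv \in E$.

Let $Q$ be a separator, and let $S$ be the set of nodes reachable from $A \sem Q$ without entering $Q$. Take all copies of the nodes in $Q$, the columns of $I \cap S$, and the rows of $I \sem (S \cup Q)$. This is a vertex cover of capacity $c(I)+c(Q)$.

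Conversely, let $W$ be a vertex cover, and let $Q$ be the set of nodes all of whose copies are in $W$. Every node of $I$ has a copy in $W$, so $c(Q)=c(W)-c(I)$. Suppose that a path from $A$ to $B$ avoids $Q$; we may assume that its inner nodes are in $I$. The row of its first node is not in $W$. Hence the column of the second node is in $W$, so the row of that node is not, and so on. Thus the column of the last node is in $W$, and this node is in $Q$, a contradiction. Consequently, a minimum vertex cover yields a minimum separator.

Now add a row of amount $c(I \cup B)$ and a column of amount $c(A \cup I)$, and let the amounts of the other nodes be their capacities. Give cost $0$ to the edges of the bipartite graph and cost $1$ to all other pairs. Apply Theorem~\ref{t2}. The zero cost part of an optimal solution is a maximum $c$-matching. A minimum vertex cover is obtained from it by the usual alternating search from the unsaturated rows. The search needs $O(n)$ NN operations if we keep the unreached columns in a structure, and delete each column when it is reached.
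\end{proof}

Suppose that we are given $p$ pairs $s,t$. Let $M_p$ be the time for multiplying an $n \times n$ matrix by an $n \times p$ matrix. We execute the $p$ runs of Lemma~\ref{l:pair} together, and let them share matrix products. Such sharing was used in \cite{T1} to verify cuts.

Fix a parameter $\beta$. An adjacency structure stores, for an earlier version $S_0$ of its set, the numbers of in-neighbors and out-neighbors that each node has in $S_0$. It also stores the list of updates made since then. Initially $S_0$ is empty and no numbers are stored. A query corrects the stored numbers by scanning the list. When the list reaches length $\beta$, the run pauses and requests the numbers for the current set.

Once every run has paused or ended, we put the characteristic vectors of the requested sets into an $n \times p$ matrix. Multiplying it by the adjacency matrix of $G$, and by its transpose, serves all the requests. Each run pauses at most $n^{1+o(1)}/\beta$ times. The total time is therefore
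\[
n^{1+o(1)}\left(p\beta+M_p/\beta\right)=n^{1+o(1)}\sqrt{pM_p}
\qquad \mbox{for } \beta=\left\lceil\sqrt{M_p/p}\,\right\rceil .
\]
The choices $p=n^2$ and $p=n$ give the two bounds of Theorem~\ref{t1}.

\section{The transportation problem (Theorem~\ref{t2})} \label{s3}

In this section and the next, $V=X \cup Y$ and $n=|V|$ is sufficiently large. Let $C \geq 1$ bound the costs, and let $U=b(X) \geq 1$. The {\bf slack} of a pair $e=uv$ under $y \in \mathbb{R}^V$ is $s_e(y)=\ell_e+y_u-y_v$. For the analysis, fix an optimal solution $x^*$, of cost $\opt$. For every $y$ let
\[
\gap(y)=\sum_e x^*_e s_e(y)=\opt+\sum_{u \in X}b_uy_u-\sum_{v \in Y}b_vy_v \ .
\]
Up to an additive constant, this is a known linear function. The dual problem is to minimize it subject to non-negative slacks, and its minimum is $0$.

There is an optimal dual solution in $[0,C]^V$. To get one, shift an optimal $y$ so that its minimum over the rows is $0$; then $y_v \leq C$ for all columns $v$. Truncating all values to $[0,C]$ keeps the slacks non-negative and does not increase the gap.

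We use the parameters
\[
K=2^{\lceil\sqrt{\log n}\rceil}, \qquad L=\lceil(\log n)^{1/4}\rceil, \qquad d=\lceil n^{2/L}\rceil, \qquad F_i=CU(6/K)^{i-1} \ .
\]
The algorithm has $T$ rounds, where $T$ is the least index with $F_T \leq 1$. Thus $T=O(\sqrt{\log n})$ and $K^T=n^{O(1)}$, while $d$, $K^L$, and $(\log n)^{O(T+L)}$ are all $n^{o(1)}$.

Our weights will be rationals with polylogarithmically many bits. These reduce to integer weights at a polylogarithmic overhead. Keep the set in a trie ordered by the fractional parts of the weights, with a structure for the integer parts at each trie node. Since the costs are integers, the first leaf that attains the integer minimum attains the true minimum.

\begin{definition}
A {\bf rectangle} is a set $X' \times Y'$ with $X' \subs X$ and $Y' \subs Y$; its nodes are $X' \cup Y'$. A {\bf threshold graph} on these nodes is a set of the form $\{e \in X' \times Y':s_e(p) \leq \theta\}$, for a real vector $p$ and a real number $\theta$.
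\end{definition}

We may absorb $\theta$ into $p$. A threshold graph on $\nu$ given nodes is then determined by a face of an arrangement of at most $\nu^2/4$ hyperplanes in $\mathbb{R}^\nu$. So there are at most $n^{2\nu}$ such graphs. The neighbors of a node within a stored set can be listed by $O(1)$ NN operations each: query and delete repeatedly, and then undo the deletions.

\begin{lemma} \label{l:sample}
Given a threshold graph $D$ on $\nu$ nodes, we can compute a multiset $H$ of $O(d\nu\log^4 n)$ pairs of $D$, by $\tO(d\nu)$ time and NN operations, such that w.h.p.\ the following holds. Take any threshold graph $D'$ on these nodes and any partition of the nodes, and let $Z$ be the set of pairs in $D \cap D'$ that join distinct parts. If at most $\nu$ members of $H$ lie in $Z$, then $|Z| \leq |D|/d$.
\end{lemma}
\begin{proof}
Give each column a random string of $\lceil\log n\rceil$ bits, and build a structure for the columns with each prefix. Consider a row $u$ of degree $\Delta \geq 1$. By the Chernoff bound, for a suitable constant $c$, w.h.p.\ the number of neighbors of $u$ with any given prefix of length $i$ is between $\Delta 2^{-i-1}-c\log n$ and $\Delta 2^{-i+1}+c\log n$.

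Find the least $i$ such that fewer than $2c\log n$ neighbors of $u$ have the prefix $0^i$. This takes $\tO(1)$ operations. Split the pairs of $D$ at $u$ into $2^i$ {\em cells} by their prefixes of length $i$. The bounds above give $2^i \leq \Delta$, and show that each cell has $O(\log n)$ pairs. So over all rows there are at most $|D|$ cells, and any cell can be listed by $\tO(1)$ operations.

If $D$ is empty there is nothing to do. Otherwise, draw $\lceil d\nu\log^3 n\rceil$ cells uniformly and independently, and put their pairs into $H$. A fixed set $Z \subs D$ with $|Z|>|D|/d$ meets an $\Omega(1/(d\log n))$ fraction of the cells. The probability that at most $\nu$ draws meet it is $\exp(-\Omega(\nu\log^2 n))$. A union bound over the at most $n^{3\nu}$ choices of $D'$ and of the partition finishes the proof.
\end{proof}

We also need expander decompositions. The following is the result of Li \& Saranurak \cite{LS}, with unit demands and with their parameter $\eps$ set to $1$.

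\begin{theorem}[\cite{LS}] \label{t:exp}
There is $\psi=n^{-o(1)}$ for which the following holds. The nodes of a multigraph with $\nu$ nodes and $m' \leq n^{O(1)}$ edges can be partitioned into {\bf clusters}, in time $(m'+\nu)n^{o(1)}$, so that at most $\nu$ edges join distinct clusters, and every partition of a cluster into two sets $S,S'$ is crossed by at least $\psi\min\{|S|,|S'|\}$ edges.
\end{theorem}

Let $\Delta$ be a real vector on a cluster, with median $c$. Integrating the last inequality over the level sets of $\Delta$ gives
\begin{equation} \label{e:poincare}
\sum_v|\Delta_v-c| \leq \frac{1}{\psi}\sum_{uv}|\Delta_u-\Delta_v| \ ,
\end{equation}
where the sums range over the nodes and over the edges of the cluster.

\begin{definition}
A {\bf piece} $P$ is a rectangle, with node set $V_P$, together with a {\bf scale} $\si_P>0$, a {\bf level} $j_P \in \{0,\ldots,L\}$, and a non-negative function $\rho_P$ on its pairs of the form $\rho_P(e)=\gamma s_e(p)$ with $\gamma>0$. Let $D_P$ be the threshold graph $\{e \in P:\rho_P(e) \leq T\}$. The {\bf spread} of $\Delta \in \mathbb{R}^V$ over a family of pieces is
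\[
\|\Delta\|=\sum_P\frac{K^{2j_P}}{\si_P}\min_{c \in \mathbb{R}}\sum_{v \in V_P}|\Delta_v-c| \ .
\]
\end{definition}

The algorithm maintains a vector $y$, a family of pieces, and a growing set of {\bf listed} pairs. A {\bf candidate} is a vector $y^* \in [0,C]^V$ with $\gap(y^*) \leq 0$ and with $s_e(y^*) \geq 0$ for all pairs $e$ listed so far. An optimal dual solution in $[0,C]^V$ is always a candidate. At the start of round $i$ the following will hold.
\begin{enumerate}[(a)]
\item $s_e(y) \geq -\si_P$ for every piece $P$ and every $e \in P$.
\item $|D_P| \leq d^{j_P}$ for every piece $P$.
\item Every pair $e$ can be assigned to a piece $P(e) \ni e$ with $\rho_{P(e)}(e) \leq i$, so that $\sum_e x^*_e\si_{P(e)} \leq F_i$.
\item $\|y^*-y\| \leq R$ for every candidate $y^*$.
\end{enumerate}

The bound $R$ is defined as follows. A round will multiply the number of pieces containing a node by $O(\log n)$, so $\sum_P|V_P|=n^{1+o(1)}$ throughout. Fix $h=n^{1+o(1)}$ that bounds both this sum and the total size of the multisets that Lemma~\ref{l:sample} produces for the pieces of a round. Then let
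\[
R=14\,TK^{2L+2}h/\psi=n^{1+o(1)} \ .
\]
We start with $y=0$ and the single piece $X \times Y$, with scale $C$, level $L$, and $\rho(e)=\ell_e/C$. This satisfies (a)--(d).

\medskip

We now describe round $i$. Let $f=F_i/K$ and $\la_P=TK\si_P$. Apply Lemma~\ref{l:sample} to every $D_P$, and list the pairs of the resulting multiset $H_P$.

Next we solve a convex program. Its variable vector $z$ consists of a new vector $y' \in \mathbb{R}^V$, a center $z_P$ for every piece, and a copy $z_{v,P}$ for every $v \in V_P$. Define
\begin{align*}
N(z)&=\sum_P\frac{K^{2j_P}}{\si_P}\sum_{v \in V_P}|z_{v,P}-z_P-y_v| \ ,
\qquad \xi(z)=\sum_P\sum_{v \in V_P}|z_{v,P}-y'_v| \ , \\
\Ga(z)&=\gap(y')+\frac{f}{R}N(z)+M\xi(z)+\frac{f}{h}\sum_P\sum_{e \in H_P}\Big(2-\frac{s_e(y')}{\la_P}\Big)^+ .
\end{align*}
Here $a^+=\max\{a,0\}$ and $M=\max\{2U,\ 20Kf/\min_P\si_P\}$. The terms of the last sum, called the {\bf sample terms}, favor large slacks on the sampled pairs.

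For $e=uv \in P$ let $s_{e,P}(z)=\ell_e+z_{u,P}-z_{v,P}$. Let $B=10\max\{C,\max_v|y_v|,\max_P\la_P\}$. We call $z$ {\bf admissible} if its coordinates lie in $[-B,B]$ and
\[
s_{e,P}(z) \geq -\si_P/(2K) \qquad \mbox{for all } P \mbox{ and } e \in P \ .
\]
A round changes scales by factors $K^{\pm 1}$, so over the $T$ rounds all these parameters and their inverses stay bounded by $n^{O(1)}$.

The {\bf lift} $z^*$ of a candidate $y^*$ has $y'=y^*$ and $z_{v,P}=y^*_v$, and its center $z_P$ is a median of $y^*-y$ on $V_P$.

\begin{lemma} \label{l:basic}
The lift of a candidate $y^*$ has $\Ga(z^*) \leq \gap(y^*)+3f$. Every admissible $z$ has $\gap(y')+M\xi(z)/2 \geq -f/2$. If in addition $\Ga(z) \leq 4f$, then $N(z) \leq 5R$, $\|y'-y\| \leq 6R$, and $s_e(y') \geq -\si_P/K$ for all $P$ and $e \in P$.
\end{lemma}
\begin{proof}
The lift has $\xi=0$, and $N \leq R$ by (d). Each of its sample terms is at most $2f/h$, since the sampled pairs are listed. This proves the first claim.

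For admissible $z$ and $e \in P$ we have $s_e(y') \geq -\si_P/(2K)-\xi(z)$. By (c), $\gap(y') \geq -f/2-U\xi(z)$, which gives the second claim.

If $\Ga(z) \leq 4f$, it follows that $fN(z)/R+M\xi(z)/2 \leq 5f$. Hence $N(z) \leq 5R$ and $\xi(z) \leq \min_P\si_P/(2K)$. This gives the bound on the slacks, and also $\|y'-y\| \leq N(z)+K^{2L} \leq 6R$.
\end{proof}

The next lemma is proved in Section~\ref{s4}.

\begin{lemma} \label{l:solver}
Suppose that (a)--(d) hold, and let $\zeta \geq n^{-O(1)}$. By $n^{1+o(1)}$ time and NN operations we can w.h.p.\ list further pairs and find an admissible $z$ such that
\[
\Ga(z) \leq \Ga\big((1-\tau)z+\tau z^*\big)+\zeta
\]
for every $\tau \in [0,1]$ and for the lift $z^*$ of every vector that is still a candidate.
\end{lemma}

Apply this lemma with $\zeta=\tau_0 f$, where $\tau_0=\min_P\la_P/(4B)$. Taking $\tau=1$ and using Lemma~\ref{l:basic}, we see that every candidate satisfies
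\begin{equation} \label{e:value}
-f/2 \leq \Ga(z) \leq \gap(y^*)+4f \leq 4f \ .
\end{equation}
In particular $\gap(y') \leq 4f$, and all conclusions of Lemma~\ref{l:basic} apply to $z$.

Call a pair $e \in P$ {\bf short} if $s_e(y') \leq \la_P$. The sample terms did not succeed in making these slacks large. We show that no candidate makes them large on average.

\begin{lemma} \label{l:rigid}
For every candidate $y^*$,
\[
\sum_P\ \sum_{e \in H_P \mbox{\scriptsize\ short}}\frac{|s_e(y^*)-s_e(y')|}{\la_P} \leq 7h \ .
\]
\end{lemma}
\begin{proof}
Let $\Sigma$ be the same sum without absolute values. Move from $z$ to $(1-\tau_0)z+\tau_0z^*$. The slack of $e \in P$ changes by at most $4B\tau_0 \leq \la_P$. So the sample terms of the short pairs are linear along the move, and their sum changes by $-\tau_0f\Sigma/h$.

The rest of $\Ga$ is a convex function. By Lemma~\ref{l:basic} it is at least $-f/2$ at $z$ and at most $3f$ at $z^*$, so it increases by at most $4\tau_0f$. By Lemma~\ref{l:solver}, $\Ga$ decreases by at most $\tau_0f$. Hence $\Sigma \leq 5h$. The sum $\Sigma$ has at most $h$ terms, and each is at least $-1$ because $s_e(y^*) \geq 0$. Taking absolute values therefore adds at most $2h$.
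\end{proof}

To end a round $i<T$, apply Theorem~\ref{t:exp} to the multigraph on $V_P$ formed by the short pairs of $H_P$, for each piece $P$. Number its clusters in binary. Then replace $y$ by $y'$, and replace $P$ by the following pieces, omitting the empty ones.
\begin{enumerate}
\item A piece that equals $P$, except that its scale is $K\si_P$.
\item For every cluster, the restriction of $P$ to the cluster, with scale $\si_P/K$, level $j_P$, and function $\rho_P$.
\item If $j_P \geq 1$, two pieces for every bit position. For $a \in \{0,1\}$, take the rows of $P$ whose cluster has bit $a$ in this position, and the columns of $P$ whose cluster has bit $1-a$. These pieces have scale $\si_P/K$, level $j_P-1$, and function
\[
\rho'_P(e)=\rho_P(e)+\frac{s_e(y')+\si_P/K}{K\si_P} \ .
\]
\end{enumerate}
Both summands of $\rho'_P$ are non-negative, and $\rho'_P$ has the required form. Each node of $P$ belongs to $O(\log n)$ of the new pieces.

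\begin{lemma} \label{l:inv}
W.h.p., (a)--(d) hold at the start of round $i+1$.
\end{lemma}
\begin{proof}
Property (a) is immediate from Lemma~\ref{l:basic}.

For (b), let $Z_P$ be the set of short pairs of $D_P$ that join distinct clusters. At most $|V_P|$ members of $H_P$ lie in $Z_P$. By Lemma~\ref{l:sample}, $|Z_P| \leq d^{j_P-1}$; in particular $Z_P$ is empty if $j_P=0$. If $\rho'_P(e) \leq T$, then $e \in D_P$ and $s_e(y') \leq TK\si_P=\la_P$. So the threshold graph of a piece of type 3 is contained in $Z_P$. For the other types it is contained in $D_P$.

For (c), consider a pair $e$ with $P(e)=P$. If $s_e(y')+\si_P/K \geq K\si_P$, assign $e$ to the piece of type 1. Otherwise, if $e$ lies within a cluster, assign it to the piece of type 2 that contains it. In the remaining case $\rho'_P(e) \leq i+1 \leq T$ and $e \in Z_P$. Then $j_P \geq 1$, and we assign $e$ to a piece of type 3 that contains it. In all cases the new scale of $e$ is at most $s_e(y')+2\si_P/K$. The sum in (c) is thus at most $\gap(y')+2F_i/K \leq 6f=F_{i+1}$.

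For (d), let $y^*$ be a candidate and let $\Delta=y^*-y'$. Over the old pieces, $\|\Delta\| \leq \|y^*-y\|+\|y'-y\| \leq 7R$. A piece of type 1 or 3 is contained in its parent, and its coefficient $K^{2j}/\si$ is $K$ times smaller than that of the parent. So these pieces contribute at most $O(\log n) \cdot 7R/K \leq R/2$ to the new spread.

For the pieces of type 2 we use (\ref{e:poincare}). Note that $\Delta_u-\Delta_v=s_e(y^*)-s_e(y')$ for $e=uv$. By Lemma~\ref{l:rigid}, these pieces contribute at most
\[
\sum_P\frac{K^{2L+1}}{\psi\,\si_P}\sum_{e \in H_P \mbox{\scriptsize\ short}}|s_e(y^*)-s_e(y')| \ \leq \ \frac{TK^{2L+2}}{\psi} \cdot 7h \ = \ \frac{R}{2} \ .
\]
The new spread is therefore at most $R$.
\end{proof}

After round $T$, form a sparse network. It has an uncapacitated arc of cost $\ell_e$ for each listed pair $e$, and an extra node through which any row can ship to any column at cost $C$. There are $n^{1+o(1)}$ arcs, so a minimum cost flow for the amounts $b$ is found in time $n^{1+o(1)}$ \cite{CKL}. Let $\opt'$ be its cost. Greedily pairing the flow that enters the extra node with the flow that leaves it gives a solution of the original problem, of cost at most $\opt'$. Hence $\opt' \geq \opt$.

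An optimal dual solution $y^*$ of the sparse problem has non-negative slacks on the listed pairs, and satisfies $y^*_v-y^*_u \leq C$ for all pairs $uv$. As before, we can shift and truncate it into $[0,C]^V$. Its gap is $\opt-\opt' \leq 0$, so it is a candidate. Inequality (\ref{e:value}) for round $T$ now gives $\opt'-\opt \leq 5F_T/K<1$. Both values are integers, so they are equal and our solution is optimal.

Theorem~\ref{t2} is thereby reduced to Lemma~\ref{l:solver}.

\section{Minimization with hidden constraints (Lemma~\ref{l:solver})} \label{s4}

Admissibility may involve quadratically many constraints. We first give two lemmas that let us reveal only a few of them. A graph is {\bf sparse} if it has at most $2d$ times as many edges as nodes.

\begin{lemma} \label{l:color}
Color the nodes of a rectangle uniformly at random with $d$ colors, and repeat this independently $\chi=\lceil c\log n\rceil$ times, for a large constant $c$. W.h.p., every threshold graph on these nodes, or on a subset of them, is sparse or has a monochromatic edge in one of the colorings.
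\end{lemma}
\begin{proof}
In one coloring, $2d$ given nodes receive at most $d/2$ colors with probability at most $2^d2^{-2d}=2^{-d}$. This happens in at least half of the colorings with probability at most $2^{\chi}2^{-d\chi/2}$. There are at most $n^{2d}$ such sets. So w.h.p.\ both sides of the rectangle are {\em good}: any $2d$ nodes of the side receive more than $d/2$ colors in at least half of the colorings.

A threshold graph that is not sparse has an induced subgraph of minimum degree at least $2d$, and this is again a threshold graph. Fix such a subgraph, with $\nu$ nodes. Expose the colors on the side of the rectangle where it has fewer nodes, and suppose that this side is good. Each of its at least $\nu/2$ nodes on the other side avoids monochromatic edges in all colorings with probability at most $2^{-\chi/2}$, independently of the others. All of them do so with probability at most $2^{-\chi\nu/4}$. There are at most $n^{3\nu}$ threshold graphs with $\nu$ nodes, so a union bound proves the lemma.
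\end{proof}

Now let the nodes of a rectangle carry weights $p$ that change online. A {\bf move} changes one weight by $\pm\de$. Given a threshold $\theta$, a pair $e$ becomes {\bf marked}, permanently, when $s_e(p) \leq \theta$ holds for the first time.

\begin{lemma} \label{l:monitor}
Suppose that no pair is marked initially, that $s_e(p) \geq \theta-10\de$ always holds for all pairs, and that every threshold graph consisting of marked pairs is sparse. Then we can report each pair at the moment it becomes marked. For $\nu$ nodes and $q \leq n^{O(1)}$ moves, the time, the number of NN operations, and the number of marked pairs are $\tO(d(\nu+q))$.
\end{lemma}
\begin{proof}
We use the logarithmic method of Bentley \& Saxe \cite{BS}. An {\em event} is the initial placement of a node, or a move. It creates a {\em version} of the node, with a fixed weight, that lives until the next event of this node. Before event number $t$, split the earlier events into $O(\log n)$ dyadic {\em blocks} according to the binary expansion of $t-1$. For each block, keep the live row versions and the live column versions created in it in two structures. A block of $2^j$ events is used during the next $2^j$ events, which we call its {\em period}. Maintaining these structures takes $O(\log n)$ amortized operations per event.

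Consider a move of a column $v$; rows are symmetric, with smaller weights in place of larger ones. For each current block, check whether $p_v$ is larger than in all earlier searches of this block by $v$. If so, search the block by listing its live row versions $u$ with $s_{uv}(p) \leq \theta$. Skipping the search is safe, since a block only loses versions.

It remains to bound the number of pairs listed. A version $u$ in a block is listed at most $11$ times for the same $v$, because each repetition has a slack smaller by at least $\de$. So it suffices to count the distinct pairs $u,v$ listed for one block.

Let the block have $2^j$ events. Each of its row versions is alive during a prefix of the period. Split this prefix into $O(\log n)$ dyadic intervals. For a dyadic interval $I$ of the period, define a threshold graph $G_I$ with threshold $\theta$. Its rows are the versions that have $I$ in their splitting, with their fixed weights. Its columns are the columns with an event in $I$, each with the largest weight that these events give it.

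Every listed pair is an edge of some $G_I$. Conversely, every edge of $G_I$ is marked, since its row has the same weight throughout $I$. Thus each $G_I$ is sparse. These graphs have $O(2^j\log n)$ nodes in total, and hence $O(d2^j\log n)$ edges. Summing over all blocks gives the bound.
\end{proof}

The optimization relies on the dynamic min-ratio cut data structure of van den Brand, Chen, Kyng, Liu, Meierhans, Probst Gutenberg \& Sachdeva, including its procedure for detecting changed potential differences.

\begin{theorem}[\cite{BCK}] \label{t:ds}
Consider a graph with at most $m'$ nodes and edges, with edge capacities $r$ that are polynomially bounded above and below, a gradient $g$ on the nodes with zero sum, and node potentials $z$. Write $|\Delta|_r=\sum_{ab}r_{ab}|\Delta_a-\Delta_b|$, and let $0<\eps<1$. For some $\alpha=(m')^{o(1)}$, a deterministic data structure maintains an implicit node set $S$, the value $g(S)$, and a value $\bar{r} \geq |{\bf 1}_S|_r$, such that
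\[
\frac{g(S)}{\bar{r}} \leq \frac{1}{\alpha}\min_\Delta\frac{\langle g,\Delta\rangle}{|\Delta|_r} \ .
\]
It supports edge insertions and deletions, transfers of gradient between two nodes, and reading a potential. It also supports a {\bf step}, which adds $\eta{\bf 1}_S$ to $z$ for a given $0<\eta \leq 1/\bar{r}$. A step reports a set of edges that includes every $ab$ for which $r_{ab}(z_a-z_b)$ has changed by at least $\eps$ since $ab$ was inserted or last reported. Initialization and $q$ operations take time $(m'+q)(m')^{o(1)}/\eps$.
\end{theorem}

Our graph will have size at most $n^2$. We fix $\alpha=n^{o(1)}$ accordingly, with $\alpha \geq 1$, and set $\eps=1/(40\alpha)$.

\subparagraph*{The linear program.}
The functions $\Ga$ and $N$ consist of a linear part and $O(R)$ terms $c(z_1-z_2-\beta)^+$, with $c>0$ and $|\beta| \leq B$. Replace each such term by $c(z_3-z_2)$, using a new variable with $z_3 \geq z_2$, $z_3 \geq z_1-\beta$, and $z_3 \leq 3B$. Now $\Ga$ and $N$ are linear. They dominate their earlier values, with equality when the new variables are as small as possible. These constraints, and the bounds $\pm B$ on the original variables, are the {\bf basic constraints}. We measure all variables relative to one additional ground variable. Then every constraint bounds the difference of two variables, and all gradients have zero sum.

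For each piece $P$ we build a tree of rectangles with root $P$ at depth $0$. A rectangle of depth less than $L$ is colored as in Lemma~\ref{l:color}. It has one child for each coloring and each color, induced by the nodes of this color; empty children are omitted. A node of $P$ belongs to $O(\chi^L)=n^{o(1)}$ rectangles of the tree. Since $d^L \geq n^2$, w.h.p.\ every rectangle of depth $L$ has at most $2d$ nodes. We assume this, and also that the conclusion of Lemma~\ref{l:color} holds for all colored rectangles.

Let $\de_P=\si_P/(20K(L+1))$ and $\theta_{i,P}=10(L+1-i)\de_P$. For every rectangle of depth $i$ in the tree of $P$, and every pair $e$ in it, we impose the {\bf hidden constraint}
\[
s_{e,P}(z)+\theta_{i,P} \geq 0 \ .
\]
At depth $0$ these are exactly the conditions for admissibility. The lift of an optimal dual solution satisfies all constraints. By Lemma~\ref{l:basic}, a minimizer $z^\circ$ of $\Ga$ subject to all basic and hidden constraints therefore has $N(z^\circ) \leq 5R$.

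The starting point $z^0$ has $y'=y$ and $z_P=0$, with $z_{v,P}=y_v$ for columns and $z_{u,P}=y_u+\si_P$ for rows. By (a), all $s_{e,P}(z^0)$ are non-negative. We put the new variables an inverse polynomial amount above their smallest values. Then $N(z^0) \leq 2R$, and every constraint has slack at least some $t_0 \geq n^{-O(1)}$ at $z^0$. We may assume $t_0 \leq \min_P\de_P$.

\subparagraph*{The algorithm.}
Initially only the basic constraints are {\bf active}. Let $t_a$ denote the slack of constraint $a$; it never exceeds $6B$. We decrease the potential function
\[
\Phi=\frac{\Ga(z)-\Ga(z^\circ)}{\mu}+A \cdot N(z)+\sum_{a \mbox{\scriptsize\ active}}\phi(t_a) \ ,
\qquad \phi(t)=\ln\frac{6B}{t}+\frac{\eps_0}{t} \ .
\]
The parameter $\mu$ starts at a polynomially large value for which the first term is at most $1$. It is repeatedly halved, down to an inverse polynomial value. We will choose $A=n^{o(1)}$ with $A \geq 4K(L+1)$, and an inverse polynomial $\eps_0 \leq t_0$. The only purpose of $\eps_0$ is to keep the capacities polynomially bounded.

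We run Theorem~\ref{t:ds} on a graph whose nodes are the variables. It has two kinds of edges.
\begin{itemize}
\item Each active constraint $a$ gives an edge between its two variables. Its capacity is $r_a=|\phi'(\tilde{t}_a)|$, where $\tilde{t}_a$ is a stored value of the slack. When the edge is reported we read $t_a$. If $r_a|t_a-\tilde{t}_a| \geq \eps$, we set $\tilde{t}_a=t_a$ and replace the edge.
\item For each $v \in V_P$ there is a {\bf tracking edge} between $z_{v,P}$ and $z_P$, of capacity $AK^{2j_P}/\si_P$. We keep a weight $p_{v,P}$, initially equal to $z_{v,P}-z_P$. When the edge is reported we read this difference. If it is at distance at least $\de_P$ from $p_{v,P}$, we move $p_{v,P}$ towards it by $\de_P$.
\end{itemize}
The gradient $g$ is that of the linear function $\Ga/\mu+AN-\sum_a r_at_a$, with the sum taken over the active constraints.

In each rectangle of depth $i$ in the tree of $P$, we run Lemma~\ref{l:monitor} with the weights $p_{\cdot,P}$ and with threshold $6\de_P-\theta_{i,P}$. When a pair is marked, we list it and activate its hidden constraint for this rectangle.

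The main loop is as follows. If $g(S)/\bar{r} \leq -10\eps$, we make a step, where $\eta$ is a power of two with $\eps/2 \leq \eta\bar{r} \leq \eps$, and process the reports. Otherwise we say that the algorithm {\bf stalls}. It then halves $\mu$, or stops if $\mu$ has its final value. The coefficients of $\Ga$ and $N$ have a short common denominator, and the estimates below leave room for rounding each $r_a$ to $O(\log n)$ bits. So all numbers have polylogarithmic length.

\begin{lemma} \label{l:step}
Every step decreases $\Phi$ by at least $\eps^2$, and all basic and hidden constraints always hold strictly. A constraint of piece $P$ has slack at least $2\de_P$ when it is activated. Moreover, the assumptions of Lemma~\ref{l:monitor} hold in every rectangle.
\end{lemma}
\begin{proof}
Before a step, every active constraint has $r_a|t_a-\tilde{t}_a| \leq 2\eps$. The step $\Delta$ has $|\Delta|_r \leq \eta\bar{r} \leq \eps$, and $r_a \geq 1/\tilde{t}_a$. So throughout the step, $t_a$ is within a factor $1 \pm 3\eps$ of $\tilde{t}_a$. In particular $t_a$ stays positive, and $|\phi'(t_a)|$ is within a factor $1 \pm 7\eps$ of $r_a$. The change in $\Phi$ is thus at most
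\[
\langle g,\Delta\rangle+7\eps|\Delta|_r \leq -3\eps\,\eta\bar{r} \leq -\eps^2 \ .
\]

Fix a piece $P$, and drop it from the notation for $p$, $\de$, and $\theta_i$. Between two readings, $z_{v,P}-z_P$ changes by at most $2\eps\si_P/A \leq \de/4$. So it is always within $2\de$ of $p_v$, and
\begin{equation} \label{e:near}
|s_e(p)-s_{e,P}(z)| \leq 4\de \qquad \mbox{for all } e \in P \ .
\end{equation}
While a pair of a rectangle of depth $i$ is unmarked, $s_e(p)>6\de-\theta_i$. By (\ref{e:near}), its hidden constraint then has slack larger than $2\de$. Processing reports does not change $z$, so this also holds when the constraint is activated. Hence all constraints always hold strictly.

Initially $s_e(p) \geq 0>6\de-\theta_i$, so no pair is marked. By feasibility and (\ref{e:near}), every pair of a rectangle of depth $i$ always has $s_e(p)>-\theta_i-4\de$. This is the threshold of the rectangle minus $10\de$, as Lemma~\ref{l:monitor} requires.

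Apply the same inequality at depth $i+1$. A pair of a child rectangle always has $s_e(p)>-\theta_{i+1}-4\de=6\de-\theta_i$, so it is never marked in the parent. In other words, no marked pair of the parent is monochromatic. By Lemma~\ref{l:color}, threshold graphs of marked pairs are sparse. At depth $L$ this is trivial, since there are at most $2d$ nodes.
\end{proof}

Let $W=AR$. We analyze the run as long as at most $W$ hidden constraints have been activated, and show below that this limit is never exceeded. In this part of the run there are $O(W)$ active constraints.

\begin{lemma} \label{l:stall}
Suppose that the algorithm stalls at $z$. If $\eps_0$ is a small enough inverse polynomial, then every $z'$ that satisfies the active constraints has
\[
\Ga(z)-\Ga(z') \leq \mu \cdot O\big(W+A \cdot N(z')\big) \ .
\]
\end{lemma}
\begin{proof}
Since $10\eps\alpha=1/4$, a stall implies that $\langle g,\Delta\rangle \geq -|\Delta|_r/4$ for all $\Delta$. Take $\Delta=z'-z$, and let $t'_a \geq 0$ be the slacks at $z'$. Then
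\begin{align*}
\langle g,\Delta\rangle&=\frac{\Ga(z')-\Ga(z)}{\mu}+A\big(N(z')-N(z)\big)-\sum_ar_a(t'_a-t_a) \ , \\
|\Delta|_r&\leq A\big(N(z')+N(z)\big)+\sum_ar_a(t'_a+t_a) \ .
\end{align*}
As $N(z) \geq 0$, it follows that
\begin{equation} \label{e:stall}
\frac{\Ga(z)-\Ga(z')}{\mu}+\frac{3}{4}\sum_ar_at'_a \ \leq \ \frac{5}{4}\sum_ar_at_a+\frac{5}{4}A \cdot N(z') \ .
\end{equation}

It remains to show that $r_at_a=O(1)$ for each $a$. We have $r_at_a \leq (1+3\eps)(1+\eps_0/\tilde{t}_a)$. Apply (\ref{e:stall}) with $z'=z^0$, so that all $t'_a \geq t_0$. A constraint with $t_a \leq t_0/2$ contributes at least $r_at_0/8$ more to the left side than to the right side. Any other constraint has $r_at_a=O(1)$ and $r_a=O(1/t_0)$. The remaining terms are polynomially bounded.

Hence every $r_a$ is bounded by a polynomial in $n$ that does not depend on $\eps_0$. Let $\eps_0$ be smaller than the inverse of this polynomial. Then $\tilde{t}_a \geq 1/r_a \geq \eps_0$, so $r_at_a \leq 3$. Now (\ref{e:stall}) gives the lemma.
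\end{proof}

\subparagraph*{The running time.}
All constraints hold at all times, so $\Ga(z) \geq \Ga(z^\circ)$ and every term of $\Phi$ is non-negative. Initially $\Phi=\tO(W)$. An activation increases $\Phi$ by $O(\log n)$. Halving $\mu$ increases it by $(\Ga(z)-\Ga(z^\circ))/\mu$, which is $O(W)$ by Lemma~\ref{l:stall}, since $N(z^\circ) \leq 5R$. There are $O(\log n)$ halvings. Thus $\Phi=\tO(W)$ throughout, which also bounds all capacities by a polynomial.

By Lemma~\ref{l:step} there are $\tO(W/\eps^2)$ steps, and the sum of $|\Delta|_r$ over all steps is $\tO(W/\eps)$. Each replacement of a constraint edge accounts for at least $\eps$ in this sum, so there are $\tO(W/\eps^2)$ replacements.

Right after a move, $p_{v,P}$ is within $\de_P/4$ of $z_{v,P}-z_P$. This difference must therefore change by at least $\de_P/2$ before the next move. On the tracking edge, such a change contributes at least $A\de_P/(2\si_P)=\Omega(A/(KL))$ to the sum. The total number of moves is hence
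\[
\tO\Big(\frac{W}{\eps} \cdot \frac{KL}{A}\Big)=\tO(KR/\eps) \ ,
\]
and this bound does not depend on $A$. Each move is passed to $O(\chi^L)$ rectangles. By Lemma~\ref{l:monitor}, the number of activations and the number of NN operations are $\tO(d\chi^LKR/\eps)$.

Choose $A=(d\chi^LK/\eps)\log^c n$ for a large enough constant $c$. Then the bound on activations is less than $W=AR$. This bound also covers the activations caused by the latest step, so the limit $W$ is never exceeded. Since $A=n^{o(1)}$, the total time and the number of NN operations are $n^{1+o(1)}$.

\subparagraph*{The output.}
The final point $z$ is admissible. Let $z^*$ be the lift of a vector that is still a candidate. The pair of every active hidden constraint is listed, so $z^*$ satisfies all active constraints. The same is true for $z'=(1-\tau)z+\tau z^*$, with the new variables set to their smallest values. Since $N(z')=n^{O(1)}$, Lemma~\ref{l:stall} gives $\Ga(z) \leq \Ga(z')+\zeta$, provided that the final value of $\mu$ is a small enough inverse polynomial.

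Lemma~\ref{l:solver} follows, and with it Theorems \ref{t2} and \ref{t1}.

\section{Points and disks in the plane (Theorem~\ref{t3})} \label{s5}

We use two known data structures for a dynamic set of points $u$ in the plane with weights $w_u$. Given a point $v$, the structure of Kaplan, Mulzer, Roditty, Seiferth \& Sharir \cite{KMR} finds a point that minimizes $|u-v|+w_u$. The structure of Chan \cite{Ch} for lower envelopes of planes finds a point that minimizes $|u-v|^2+w_u$. Both take polylogarithmic expected amortized time per operation.

For (i), a disk with center $v$ and radius $r_v$ meets one of the stored disks exactly when $\min_u(|u-v|-r_u) \leq r_v$. The disk itself can be removed for the duration of the query. This gives an adjacency structure, and Lemma~\ref{l:pair} applies.

For (ii), the squared length of the longest edge is a polynomially bounded integer, and we find it by binary search. To test a value $\theta$, give cost $0$ to the pairs with $|u-v|^2 \leq \theta$ and cost $1$ to the others. We check by Theorem~\ref{t2} whether a perfect matching of cost $0$ exists. Adjacency operations are ordinary nearest neighbor operations here. The sparse flow at the end of Section~\ref{s3} can be taken integral, so the solution is a matching.

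For (iii) with squared distances, the second structure performs the NN operations directly. For Euclidean distances, let $\Lambda=\lceil n^c\,b(X)\rceil$ and use the costs $\ell_{uv}=\lceil\Lambda|u-v|\rceil$. An optimal plan for these costs is within $b(X)/\Lambda \leq n^{-c}$ of the Euclidean optimum. For integer weights, a point that minimizes $|u-v|+w_u/\Lambda$ also minimizes $\ell_{uv}+w_u$. So the first structure performs the NN operations, and Theorem~\ref{t3} is proved.

\end{document}
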